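\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[thm]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\ep}{\varepsilon}
\newcommand{\K}{\mathcal K}
\newcommand{\HH}{\mathcal H}
\newcommand{\lp}{\lessapprox}
\newcommand{\gp}{\gtrapprox}
\newcommand{\jt}{\langle t\rangle}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\title[Small data blow-up on product spaces]{Small data blow-up for the nonlinear Schr\"odinger equation on product spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study the cubic Schr\"odinger equation on $\R\times M$, where $M$ is a Baire generic rectangular torus of large, fixed dimension. We prove that the focusing equation has solutions which blow up in finite time, although their data are arbitrarily small in all Sobolev spaces. For both signs of the nonlinearity, generic data give solutions which are unbounded in $L^\infty$.
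\end{abstract}
\maketitle

\section{Introduction}

On a product $\R^n\times M$ with $M$ compact, waves disperse only in the Euclidean variables. The fate of small solutions of
\begin{equation}\label{nls}
i\partial_tu+\Delta u=\mu|u|^2u,\qquad u(0)=u_0,\qquad \mu=\pm1,
\end{equation}
therefore depends on $n$. Tzvetkov and Visciglia \cite{TV} proved that for $n\ge2$ and every $M$, data which are small in a Sobolev space of sufficiently high order give global solutions which scatter. They pointed out that scattering cannot hold for $n=1$, and expected in its place a version of the modified scattering of Ozawa \cite{O}.

For $n=1$, the known results confirm that small solutions are global. On $\R\times\T^d$ with $d\le3$, smallness in $H^1$ is enough, see \cite{TT,IP,YYZ}. For $d\le4$ and data which are small in a weighted Sobolev space, Hani, Pausader, Tzvetkov and Visciglia \cite{HPTV} proved global existence, decay and modified scattering. They also found solutions whose high Sobolev norms grow very slowly to infinity. Irrational tori are treated in \cite{WY,CS}. On the line itself, Ifrim and Tataru \cite{IT} removed the weights for a general class of defocusing cubic equations.

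This leaves a basic question: is smallness in Sobolev spaces enough for global existence on $\R\times M$, as it is on $\R^2\times M$? We show that it is not, however many derivatives are small.

For $\mathbf L\in(0,\infty)^d$ let $\T^d_{\mathbf L}=\prod_j\R/L_j\Z$. If $u_0\in H^s(\R\times\T^d_{\mathbf L})$ and $s>\frac{d+1}2$, then \eqref{nls} has a unique maximal solution in $C([0,T_+);H^s)$. The time $T_+$ does not depend on $s$, and $\|u(t)\|_{L^\infty}$ is unbounded when $T_+<\infty$. Our main result is the following.

\begin{thm}\label{blowup}
There is an integer $d_0$ such that for every $d\ge d_0$ there is a dense $G_\delta$ set $\mathcal G\subset(0,\infty)^d$ with the following property. Let $\mathbf L\in\mathcal G$ and $\mu=-1$. Then there are data $u_{0,n}\in C_0^\infty(\R\times\T^d_{\mathbf L})$ such that
$$
\lim_{n\to\infty}\|u_{0,n}\|_{H^s}=0\quad\text{for every } s,
$$
and each of the corresponding solutions of \eqref{nls} blows up in finite time.
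\end{thm}

\begin{remark}
The torus does not depend on $s$. It may be replaced by its product with any closed manifold, since solutions lift to the product. Thus the hypothesis $n\ge2$ in \cite{TV} is sharp even for global existence.
\end{remark}

Blow-up for \eqref{nls} is classically obtained from large data, by the virial argument of Glassey \cite{G}. The recent examples for defocusing supercritical equations \cite{MRRS,OAI} also start from large data. In the other direction, the resonant cascades of \cite{CKSTT,HPTV,GG,C} start from small data and produce large Sobolev norms, but the solutions stay smooth. In Theorem~\ref{blowup} such a cascade leads to a singularity.

The sign of the nonlinearity enters only in the last step of the proof. This gives our second result, in which no smallness is assumed.

\begin{thm}\label{generic}
The set $\mathcal G$ can be chosen so that the following holds for $\mathbf L\in\mathcal G$, for both signs $\mu$ and for every $s>\frac{d+1}2$. The data $u_0$ for which
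$$
\sup_{0\le t<T_+}\|u(t)\|_{L^\infty}=\infty
$$
form a dense $G_\delta$ subset of $H^s(\R\times\T^d_{\mathbf L})$.
\end{thm}

In particular, generic small solutions of the defocusing equation do not decay, and are not even bounded. We do not know whether they blow up in finite time. The constant $d_0$ is large and we do not compute it. Our data are not small in weighted spaces, and the proof says nothing about the square torus.

The proof has three steps. First, long wave packets of bounded frequency generate waves of frequency $N\gg1$. The loss of amplitude is a power of $N$ which \emph{does not depend on the dimension}. Next, these waves imprint their structure on a weak incoming wave, in one direction of the torus at a time. Finally, this wave focuses, first in $x$ and then, once only, in $J$ directions of the torus. Its intensity gains a factor $N^J$, which beats the losses when $J$ is large.

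Several ingredients come from earlier work. Cascades along resonant rectangles go back to \cite{CKSTT}, and the use of rational approximations of the side lengths to \cite{GG}. Binary trees of rectangles driven by a background wave appear in \cite{C}. The model of Section~\ref{sec:model} is the dyadic model of fluid mechanics studied in \cite{KP}. We also use multiphase geometric optics as in \cite{CDS}, weighted estimates as in \cite{HN}, the weakness of refocusing on irrational tori as in \cite{DGG}, and Kavian's virial identity for the Dirichlet problem \cite{Ka}.

Section~\ref{sec:pert} contains two perturbation estimates. Sections~\ref{sec:model} to~\ref{sec:env} construct an approximate solution, and Section~\ref{sec:conc} turns it into an exact one. The last two sections prove Theorems~\ref{blowup} and~\ref{generic}.

\section{Two perturbation estimates}\label{sec:pert}

We fix a sign $\mu$, a large integer $J$ and a compact box $\Theta\subset(0,\infty)^J$ with nonempty interior. For $\theta\in\Theta$ and $0<h<1$, let $M=M_{\theta,h}$ be $(\R/2\pi\Z)^{2J}$ with normalized measure and
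$$
\Delta_M=\sum_{j=1}^J\theta_j\big(\partial_{y_j}^2+(1+h^2)\partial_{z_j}^2\big),\qquad \Delta=\partial_x^2+\Delta_M .
$$
The main parameter is $N\to\infty$. Implicit constants may depend on $J$, on $\Theta$ and on orders of differentiation.

The letter $P$ denotes a quantity bounded by $CN^A$, where \emph{the exponent $A$ is an absolute constant, independent of $J$}. It may change from line to line. We shall choose successively
$$
\ell,\ \zeta,\ b,\ \kappa\ \text{ of the form } 1/P,\qquad \alpha^2=N^{-J}P,\qquad \ep=e^{-N^A},\quad h=\ep^{1/3}.
$$
Only finitely many exponents occur. We take $J$ large compared with all of them, so that factors such as $PN^{-J/40}$ tend to zero.

We write $X\lp Y$ if $X\le C_\delta\ep^{-\delta}Y$ for every $\delta>0$. Thus every power of $N$ is $\lp1$. By interpolation, a family which is $\lp\ep^a$ in $L^2$ and $\lp1$ in every $H^s$ is $\lp\ep^a$ in every $H^s$. We set
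$$
t_0=\tau_0/\ep,\qquad t_1=-1/\ep,\qquad t_*=-N^{-3/2},\qquad I=[t_0,t_*],
$$
where $\tau_0\in[-3,-2]$ is chosen in Section~\ref{sec:env}.

Call a function $F$ on $I\times\R\times M$ \emph{negligible} if $W(t)=\int_{t_0}^te^{i(t-t')\Delta}F(t')\,dt'$ satisfies
\begin{equation}\label{negl}
\|W\|_{L^\infty_tL^2}\lp\ep^{1/3},\qquad \|W\|_{L^2_tL^\infty}\lp\ep^{1/12}.
\end{equation}
We recall from \cite[Proposition 2.1]{TV} that on any time interval containing $t'$,
$$
\|W\|_{L^\infty_tL^2}+\|W\|_{L^4_tL^\infty_xL^2(M)}\lesssim\|W(t')\|_{L^2}+\|(i\partial_t+\Delta)W\|_{L^1_tL^2}.
$$
We apply this to derivatives along $M$, and use the Sobolev embedding and $|I|\lesssim1/\ep$. It follows that $F$ is negligible if
\begin{equation}\label{crit}
\|F\|_{L^1_tL^2}\lp\ep^{1/3}\quad\text{and}\quad\|F\|_{L^1_tH^s}\lp1\ \text{ for all }s.
\end{equation}
Similarly, free waves which are $\lp\ep^{1/3}$ in every $H^s$ satisfy \eqref{negl}.

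\begin{prop}\label{stab}
Let $U\in C(I;H^s)$ with $\|U\|_{L^\infty_tH^s}\lp1$ for all $s$. Assume that $\int_I\|U\|_{L^\infty}^2\le\Gamma$, where $1\le\Gamma=o(\log(1/\ep))$, and that $(i\partial_t+\Delta)U-\mu|U|^2U$ is negligible. Then the solution with $u(t_0)=U(t_0)$ exists on $I$, and $\|u-U\|_{L^\infty_tH^s}\lp\ep^{1/3}$ for all $s$.
\end{prop}

\begin{proof}
Work on the largest interval $[t_0,t]$ on which $\int\|u\|_{L^\infty}^2\le4\Gamma$. Since $e^{C\Gamma}\lp1$, Gronwall's lemma and the estimate
\begin{equation}\label{moser}
\||u|^2u\|_{H^s}\lesssim\|u\|_{L^\infty}^2\|u\|_{H^s}
\end{equation}
give $\|u\|_{L^\infty_tH^s}\lp1$. Gronwall's lemma in $L^2$ gives $\|u-U\|_{L^\infty_tL^2}\lp\ep^{1/3}$. Hence $|u|^2u-|U|^2U$ satisfies \eqref{crit}, and so $\|u-U\|_{L^2_tL^\infty}\lp\ep^{1/12}$. This improves the assumed bound, so the interval is all of $I$.
\end{proof}

The second estimate disposes of oscillating sources. We use the slow variables
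$$
\tau=\ep t,\qquad X=\ep x/\kappa,\qquad Y=X/\tau,
$$
and call $\{|Y-1|\le b\}$ \emph{the strip}. Here $b\le1/4$.

\begin{prop}\label{osc}
Let $F(\tau,X)$ be supported in $|X|\le4$, with all derivatives $\lp1$. Let $\varphi$ be a normalized eigenfunction of $-\Delta_M$ with eigenvalue $E'\lp1$, and let $|\xi_0|\lp h$. Let $S$ be equal to
$$
\ep^{3/2}F(\tau,X)\,e^{i(\sigma x^2/4t+\xi_0x-Et)}\varphi
$$
on an interval $I'\subset I$ and to zero elsewhere. Then $S$ is negligible in each of the following cases.
\begin{enumerate}
\item[(i)] $\sigma=0$ and $|\xi_0^2+E'-E|\gp h^2$.
\item[(ii)] $\sigma\in\{-1,2\}$, $I'\subset[t_0,t_1]$, and $F$ is supported in the strip.
\item[(iii)] $\sigma=1$, $I'$ and $F$ are as in {\rm(ii)}, and $|2\xi\xi_0-\xi_0^2+E'-E|\gp h$ for $\xi\in[\kappa/4,\kappa]$.
\end{enumerate}
\end{prop}

\begin{proof}
In case (i), put $W_0=S/(E-\xi_0^2-E')$. It is $\lp\ep/h^2=\ep^{1/3}$ in $L^\infty_tH^s$ and in $L^2_tL^\infty$. On $I'$, the function $(i\partial_t+\Delta)W_0-S$ is $\lp\ep^{1/3}$ in $L^1_tH^s$. Up to a constant factor, the Duhamel integral of $S$ is the sum of $W_0$, the Duhamel integral of this error, and two free waves issued from the endpoints of $I'$. All of them satisfy \eqref{negl}.

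For $\sigma\ne0$, the Fourier transform in $x$ of $e^{i(\sigma x^2/4t+\xi_0x)}g(x)$ is
$$
(4\pi it/\sigma)^{1/2}e^{-it(\xi-\xi_0)^2/\sigma}\big(e^{i(t/\sigma)\partial_x^2}g\big)\big(2t(\xi-\xi_0)/\sigma\big).
$$
When $g=F(\tau,\ep x/\kappa)$, we have $|t|\|g''\|_{L^2}\lp\ep^{1/2}$. So dropping the operator $e^{i(t/\sigma)\partial_x^2}$ changes $S$ by a term satisfying \eqref{crit}. The Duhamel integral of what remains has a Fourier transform of modulus
$$
\Big|\int e^{it'D(\xi)}\ep\,G(\ep t',\xi)\,dt'\Big|\,|\varphi|,\qquad D(\xi)=\xi^2+E'-E-\frac{(\xi-\xi_0)^2}\sigma .
$$
Here $|G|+|\partial_\tau G|\lp1$, and $G$ is supported in $|2(\xi-\xi_0)/(\sigma\kappa)-1|\le b$. The integral is $\lp\min(1,\ep/|D(\xi)|)$.

In case (ii), $|D'|\gtrsim\kappa$ on the support of $G$. The last function is then $\lp\ep^{1/2}$ in $L^2_\xi$ and $\lp\ep$ in $L^1_\xi$. In case (iii), it is $\lp\ep^{2/3}$ in both spaces. Either way \eqref{negl} follows.
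\end{proof}

\section{A dyadic model}\label{sec:model}

Put $g_i=128^i$. For an integer $L\ge2$, consider the system
\begin{equation}\label{model}
\dot B_i=g_{i-1}B_{i-1}^2-g_iB_iB_{i+1},\quad 0\le i\le L,\qquad B(0)=(1,0,\dots,0),
\end{equation}
where $B_{-1}=B_{L+1}=0$. The sum $\sum B_i^2$ is conserved, and all the $B_i$ are positive for $t>0$.

\begin{prop}\label{cascade}
There is $T\in[\frac1{256},\frac12]$ such that $B_{i+1}\le B_i$ on $[0,T]$ and
$$
B_L(T)\ge\tfrac12\,128^{-L},\qquad \int_0^Tg_iB_i\,dt\le\tfrac14\quad(0\le i<L).
$$
\end{prop}

\begin{proof}
For $1\le i\le L$, set $\rho_i=B_i/B_{i-1}$ and $r_i=g_{i-1}B_{i-1}^2/B_i$. Let $r_0=\rho_{L+1}=0$. Then
$$
\frac{\dot B_i}{B_i}=r_i-\rho_{i+1}^2r_{i+1},\qquad
\frac{\dot r_i}{r_i}=2r_{i-1}-r_i-2\rho_i^2r_i+\rho_{i+1}^2r_{i+1}.
$$
For $i\ge2$, the ratio $\vartheta_i=r_i/r_{i-1}=128\rho_{i-1}^2/\rho_i$ therefore satisfies
$$
\frac{\dot\vartheta_i}{\vartheta_i}=r_{i-1}\Big(3-\vartheta_i-\frac2{\vartheta_{i-1}}-3\rho_i^2\vartheta_i+\rho_{i+1}^2\vartheta_{i+1}\vartheta_i+2\rho_{i-1}^2\Big),
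$$
where $2/\vartheta_1$ means $0$. As $t\to0^+$ we have $B_i\sim c_it^{2^i-1}$. Hence $\rho_i\to0$ and $\vartheta_i\to(2^i-1)/(2^{i-1}-1)\in(2,3]$.

Let $T\le\infty$ be the first time at which $\max\rho_i=1/16$. Before $T$, all the $\vartheta_i$ stay in $[3/2,4]$. Indeed, while they do, the last three terms in the bracket add up to at most $30/256<1/6$ in modulus. So the bracket is positive when $\vartheta_i=3/2$ and negative when $\vartheta_i=4$.

It follows that $\dot\rho_i/\rho_i\ge r_i(1-\frac1{64}-\frac23)\ge r_i/4$. Since $g_{i-1}B_{i-1}=r_i\rho_i$, we get $\int_0^Tg_{i-1}B_{i-1}\le4\sup\rho_i\le1/4$. In particular $B_0=\exp(-\int B_1)\ge1/2$, and $T\le1/2$.

If $\rho_i(T)=1/16$ for some $i<L$, then $\rho_{i+1}(T)=128\rho_i^2/\vartheta_{i+1}\ge1/8$, which is impossible. So $\rho_L(T)=1/16$. The identity $\rho_{i-1}^2=\vartheta_i\rho_i/128$ and a descending induction give $\rho_i(T)\ge1/128$ for all $i$. This proves the bound on $B_L(T)$. Finally $\dot B_1\le1$ gives $T\ge B_1(T)\ge1/256$.
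\end{proof}

From now on $L=2\lceil\log_2N\rceil$, so that $g_L\le P$ and $B_L(T)\ge1/P$. Since $\dot B_L\le g_L$, we can fix $\ell=1/P\le10^{-4}$ such that $B_L\ge1/P$ on $[T-5\ell,T]$.

\section{A family of resonant modes}\label{sec:modes}

We now select finitely many modes whose resonant interactions are those of \eqref{model}. Let $e_k(y)=\sqrt2\sin ky$ and
$$
\K=\{5\}\cup\{k\text{ odd}:\ N\le k\le2N\}.
$$
By a \emph{rectangle} we mean four points $p,q,p',r$ of $\Z^2$, in this cyclic order, with
$$
p+p'=q+r,\qquad (p-q)\cdot(p'-q)=0.
$$
We require that their first coordinates be nonzero and that no side be parallel to an axis. We call $r$ the child, $p$ and $p'$ its parents, and $q$ the catalyst.

For $k\in\K\setminus\{5\}$ we build a binary tree with root $(k,0)$. Choose $\iota\in\{\pm1,\pm3\}$ with $k+\iota\equiv4\pmod8$. Put $a=(k+\iota)/2$ and $m=(k-\iota)/2$. The first rectangle is
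\begin{equation}\label{top}
r=(k,0),\qquad q=(\iota,0),\qquad p=(a,m),\qquad p'=(a,-m).
\end{equation}
Note that $a\equiv2\pmod4$ and that $m$ is odd.

Next let $r$ be a point with even, nonzero first coordinate. Choose $q\equiv r\pmod4$ in $\{2,4\}\times[0,20)$, write $r-q=(2u,2w)$, and put
$$
p=q+(u-w,u+w),\qquad p'=q+(u+w,w-u).
$$
There are five choices of $q$, and at most four of them fail to give a rectangle. The parents again have even first coordinates, and $|p|,|p'|\le|r|/\sqrt2+C$. We repeat this until the root has level $L$ and the leaves have level $0$. The leaves and all catalysts are then bounded by an absolute constant.

For each $j\le J$ we take one copy of each of these trees, with its catalysts. We add one more point $(5,0)$, called the \emph{converter}. All the points so obtained are called \emph{nodes}. Different nodes are kept distinct even when they occupy the same point of $\Z^2$. There are $O(N^3)$ nodes. To a node $\nu=(k,l)$ with index $j$ we attach the eigenfunction
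$$
\varphi_\nu=e_k(y_j)e^{ilz_j}\prod_{i\ne j}e_7(y_i),\qquad -\Delta_M\varphi_\nu=E_\nu\varphi_\nu .
$$
The roots and the converter with index $j$ form one \emph{class} $\mathbf r_j$. Every other node is a class by itself, and is called \emph{single}. The first coordinate of a single node is neither in $\pm\K$ nor equal to $\pm7$.

Each class will receive an $x$-frequency $h\lambda$. We put $\Phi_\nu=h\lambda_\nu x-(h^2\lambda_\nu^2+E_\nu)t$.

Consider three free plane waves $w_1,w_2,w_3$ with frequencies $(\xi_i,k_i,l_i)\in\R\times\Z^J\times\Z^J$. Then $w_1\bar w_2w_3$ is $e^{i\Omega t}$ times a free plane wave, where
\begin{equation}\label{Omega}
\frac\Omega2=\sum_j\theta_jm_j+(\xi_1-\xi_2)(\xi_3-\xi_2)+h^2\sum_j\theta_j(l_1-l_2)_j(l_3-l_2)_j
\end{equation}
and $m_j=(k_1-k_2)_j(k_3-k_2)_j+(l_1-l_2)_j(l_3-l_2)_j$. Each of our waves is a sum of plane waves, which differ by the signs of the $k_j$. In all our interactions $|m_j|\le CN^2$. We assume that
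\begin{equation}\label{dioph}
\Big|\sum_j\theta_jm_j\Big|\ge N^{-3J}\quad\text{for all } m\in\Z^J \text{ with } 0<\max|m_j|\le CN^2 .
\end{equation}
This excludes a subset of $\Theta$ of measure $O(N^{-J})$.

\begin{prop}\label{res}
For each rectangle $R$ let $d_R$ be a real number with $|d_R|\le P$. One can choose the $\lambda$'s with $|\lambda|\le P$, and with $|\lambda-\lambda'|\ge1/P$ for distinct classes, so that the following holds. In the product of the waves $e^{i\Phi_\nu}\varphi_\nu$ of three nodes $\nu_1,\nu_2,\nu_3$, the second being conjugated, every term has $|\Omega|\gp h^2$, with two exceptions.
\begin{enumerate}
\item[(a)] $\{\nu_1,\nu_3\}=\{\nu_2,\nu\}$, the term is a multiple of the wave of $\nu$, and $\Omega=0$.
\item[(b)] $\nu_1,\nu_2,\nu_3$ are consecutive vertices of one of the rectangles $R$, and the term is a multiple of the wave of the fourth vertex. Then $\Omega=\ep d_R$ if this vertex is $q$ or $r$, and $\Omega=-\ep d_R$ otherwise.
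\end{enumerate}
Moreover $c_R=\int_M\varphi_p\varphi_{p'}\bar\varphi_q\bar\varphi_r$ is real and $c_R\ge1/2$.
\end{prop}

\begin{proof}
\emph{Choice of the frequencies.} For a rectangle $R$ with index $j$, put
$$
\gamma_R=-\theta_j(l_p-l_q)(l_{p'}-l_q)+hd_R/2 .
$$
Then $1\lesssim|\gamma_R|\le P$. Introduce independent parameters $t_j,t_R\in[1,2]$. Give $\mathbf r_j$ the value $\lambda=t_j$, and descend each tree by the rule
$$
\lambda_p=\lambda_r+t_R,\qquad\lambda_{p'}=\lambda_r+\gamma_R/t_R,\qquad\lambda_q=\lambda_r+t_R+\gamma_R/t_R .
$$
Then $\lambda_p+\lambda_{p'}=\lambda_q+\lambda_r$, and \eqref{Omega} gives the values of $\Omega$ stated in (b).

Take three classes, the second being different from the other two. The differences $Q=\lambda_1-\lambda_2$ and $Q'=\lambda_3-\lambda_2$ are nonzero linear forms in the $t$'s and their inverses. If $QQ'$ is a constant Laurent polynomial, both factors are monomials. They are then $\pm t_R$ and $\pm\gamma_R/t_R$ for some $R$. The variables occurring in $\lambda$ determine the path from the root to the node. So the three classes are consecutive vertices of $R$.

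Suppose now that $QQ'$ is not constant, and expand it in a variable $t$ on which it depends. Either $t^2$ or $t^{-2}$ has a constant coefficient of size $\gtrsim1$, or the coefficient of $t$ or $t^{-1}$ is a nonzero linear form in the other variables and their inverses. The nonzero coefficients of such a form are $\gtrsim1$, so it has modulus at least $\delta$ outside a set of measure $O(\delta^{1/2})$. The sublevel set estimate for polynomials of degree four then shows that, for any constant $c$, we have $|QQ'+c|\ge\delta^2$ outside a set of measure $O(\delta^{1/4})$.

There are at most $P$ triples of classes. Taking $\delta=1/P$, we find parameters for which all the differences $|Q|$ are at least $1/P$, and the last two terms of \eqref{Omega} have a sum of modulus at least $h^2/P$ for all these triples.

\emph{The remaining terms.} If some $m_j$ is nonzero, then $|\Omega|\gp1$ by \eqref{dioph}. So we may assume that all the $m_j$ vanish. Two situations remain.

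Suppose that $\nu_2$ is in the class of $\nu_1$, the case of $\nu_3$ being symmetric. Then $l_1=l_2$, so in each direction $k_1=k_2$ or $k_3=k_2$. In direction $j$, only the nodes of $\mathbf r_j$ have a frequency in $\pm\K$. This gives (a).

Suppose that the classes are consecutive vertices of a rectangle $R$ with index $j$. In the other directions all frequencies are $\pm7$, and so is that of the output. Assume first that the nodes themselves are vertices of $R$, with first coordinates $k_1,k_2,k_3$. Up to a global sign, $m_j=0$ means
$$
(\pm k_1-k_2)(\pm k_3-k_2)=(k_1-k_2)(k_3-k_2)\ne0 .
$$
Changing exactly one sign is impossible. Changing both requires $k_1+k_3=0$, and gives the same output. So we are in case (b).

It remains to consider the rectangle \eqref{top}, with its root replaced by any node of $\mathbf r_j$. Let $k'\in\pm\K$ be the frequency of this node. If it is $\nu_2$, the condition reads $(\pm a-k')(\pm a-k')=m^2$. Equal signs give $|k'|\in\{k,|\iota|\}$, hence $|k'|=k$. Opposite signs give $k'^2=a^2+m^2\equiv5\pmod8$, which is impossible. If it is $\nu_1$ or $\nu_3$, the condition reads $(k'-a)(\pm\iota-a)=-m^2$. The upper sign gives $k'=k$. The lower sign implies that $m+2\iota$ divides $m^2$, hence $4\iota^2$, which is false for large $N$. So the node was the root of $R$ after all.

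Finally, expand the four sines in direction $j$ into exponentials. A relation $\sum\pm k=0$ with an odd number of minus signs, combined with $k_p+k_{p'}=k_q+k_r$, would force a frequency to vanish. Hence all contributions to $c_R$ are positive, and $c_R\ge1/2$.
\end{proof}

\section{The envelope equations}\label{sec:env}

Let $\HH$ be the span of the $e_k$ with $k\in\K$, with the $L^2$ norm. We look for an approximate solution $U_d+U_s$, where
\begin{equation}\label{ansatz}
U_d=\ep^{1/2}\sum_\nu A_\nu(\tau,X)e^{i\Phi_\nu}\varphi_\nu,\qquad
U_s=\ep^{1/2}e^{ix^2/4t}e^{it\Delta_M}a(\tau,X).
\end{equation}
Here $a$ takes values in $\HH^{\otimes J}$, viewed as a space of functions of $y$. We call $U_d$ the driver and $U_s$ the signal.

The resonant terms containing only the driver are given by Proposition~\ref{res}. Consider the products of three signals, those of two signals (one conjugated) and a node, and those of a signal and two nodes of one class (one conjugated). In these products we keep the terms for which all $m_j$ vanish. In each variable $y_j$, this selects from $F\bar GH$ the part
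$$
\langle F,G\rangle H+\langle H,G\rangle F-\sum_k\hat F(k)\overline{\hat G(k)}\hat H(k)e^{iky_j}.
$$
The tensor product of these $J$ trilinear maps is bounded on $L^2$ by $3^J$. Indeed, once the diagonal indices are fixed, each of its terms is a product of three Hilbert--Schmidt matrices. The signal shares a frequency with a node only in direction $j$, and only for the class $\mathbf r_j$. We thus obtain the closed system
\begin{align}
i\mu\,\partial_\tau A_\nu&=\sum_{\nu'}c_{\nu\nu'}|A_{\nu'}|^2A_\nu
+\frac{\partial}{\partial\bar A_\nu}\sum_R4c_R\Re\big(e^{id_R\tau}A_pA_{p'}\bar A_q\bar A_r\big)+(\mathcal B(a)A)_\nu,\label{eqA}\\
i\mu\,\mathcal Da&=2\sum_{\nu\text{ single}}|A_\nu|^2a+2\sum_jH_j(A^{(j)})a+\mathcal R(a),\label{eqa}
\end{align}
with the following notation.
\begin{itemize}
\item $\mathcal D=\partial_\tau+\frac X\tau\partial_X+\frac1{2\tau}$ and $c_{\nu\nu'}=(2-\delta_{\nu\nu'})\int|\varphi_\nu|^2|\varphi_{\nu'}|^2$.
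\item $A^{(j)}\in\HH$ is the vector formed by the amplitudes of the class $\mathbf r_j$.
\item $H_j(A)$ acts on the $j$-th factor by
$$
F\mapsto\|A\|^2F+\langle F,A\rangle A-\tfrac12\sum_k|A_k|^2F_ke_k .
$$
\item $\mathcal B(a)$ is a Hermitian matrix, quadratic in $a$, of norm $\lesssim\|a\|^2$.
\item $\mathcal R$ is cubic, $\|\mathcal R(a)\|\lesssim\|a\|^3$, and $\langle\mathcal R(a),a\rangle$ is real.
\end{itemize}
The system does not depend on $\theta$, $h$ or $\kappa$. The sum $\sum|A_\nu|^2$ is constant in $\tau$, and $|\tau|\|a\|^2$ is constant on each ray $Y=\text{const}$. So smooth solutions exist for $\tau<0$, and supports are transported along these lines.

We next describe the profile that we want to give to the signal. Fix $0\le\psi\in C_0^\infty(1,2)$, not identically zero, and set
$$
f=\sum_{k\in\K\setminus\{5\}}f_ke_k,\qquad f_k=c_N(-1)^{(k-1)/2}\big(\psi(k/N)+N^{-2}\big),
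$$
where $c_N\approx N^{-1/2}$ is chosen so that $\|f\|=1$. Note that $1/P\le|f_k|\le1$. We claim that
\begin{equation}\label{loc}
\big\|(y-\tfrac\pi2+2it\partial_y)e^{it\partial_y^2}f\big\|_{L^2(0,\pi)}\lesssim N^{-1}\qquad\text{for }|t|\lesssim N^{-3/2}.
\end{equation}
Up to $O(N^{-2})$ in $L^2$, Poisson's formula writes $f(\frac\pi2+y)$ as a bounded multiple of $N^{1/2}\sum_n(-1)^n\Psi(N(y-\pi n))$, with $\Psi$ a fixed Schwartz function. For the term $n=0$, use the identity $(y+2it\partial_y)e^{it\partial_y^2}=e^{it\partial_y^2}y$ on the line. The other terms stay $O(N^{-\infty})$ in $|y|\le\pi/2$. This proves \eqref{loc}.

Let $\tau_0=-2+4\ell-T$. Choose cutoffs $0\le\chi_i\le1$ at scale $\ell$, for $i=1,2,3$, with $\chi_i$ supported in $|X+2|\le i\ell$. We take $\chi_1\not\equiv0$, and $\chi_i=1$ on $|X+2|\le(i-1)\ell$ for $i=2,3$. Catalysts and converters are called \emph{strong} nodes, and the others \emph{tree} nodes. We write
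$$
A_\nu=e^{-i\mu\omega_\nu\tau}B_\nu\times
\begin{cases}
\zeta f_k&\text{for a tree node in the tree of }(k,0),\\
\mathcal E_\nu\chi_3(X)&\text{for a catalyst},\\
\beta_j(X)&\text{for the converter with index } j,
\end{cases}
$$
where $\omega_\nu(X)=\sum_{\nu'\text{ strong}}c_{\nu\nu'}|A_{\nu'}(\tau_0,X)|^2$. At $\tau=\tau_0$ we prescribe $B_\nu=\chi_2$ for leaves, $B_\nu=0$ for the other tree nodes, and $B_\nu=1$ for strong nodes.

If a rectangle $R$ in the tree of $(k,0)$ has parents of level $i$, we define $\mathcal E_q$ by
$$
-2i\mu c_R\zeta f_k\bar{\mathcal E}_q=g_i .
$$
Thus $|\mathcal E_q|\gtrsim1/\zeta$. The modulus $\beta=|\beta_j|$ is the multiple of $\chi_1$ for which
\begin{equation}\label{area}
\int2\zeta B_L(\tau-\tau_0)\beta(\tau)\,d\tau=\frac\pi2 .
\end{equation}
The argument of $\beta_j$ is fixed in the proof of Proposition~\ref{signal}. Finally we set
$$
d_R=\mu(\omega_p+\omega_{p'}-\omega_q-\omega_r)\quad\text{on the support of }\chi_2 .
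$$
This is a constant. Indeed $\chi_3=1$ there, and a given converter has the same coefficient $c_{\nu\nu'}$ with the four vertices of $R$. Note also that the roots with index $j$ share the same $\omega_\nu$, since no strong node has a frequency in $\K\setminus\{5\}$.

\begin{prop}\label{driver}
For a suitable $\zeta=1/P$, the solution $A^0$ of \eqref{eqA} with $a=0$ satisfies $|A^0|+|\partial_XA^0|\le P$ on $[\tau_0,\tau_0+T]$. When $|X+2|\le\ell$ and $|\tau+2|\le\ell$,
$$
B_\nu=B_L(\tau-\tau_0)\big(1+O(N^{-2})\big)\ \text{ for roots},\qquad B_\nu=1+O(N^{-2})\ \text{ for converters}.
$$
Moreover $|B_\nu|=1$ for converters, and $|B_\nu|\le2$ for tree nodes, on $[\tau_0,\tau_0+T]$.
\end{prop}

\begin{proof}
Outside the support of $\chi_2$ the $B_\nu$ are constant, so we work on this support. By \eqref{eqA}, the increment $|A_q|^2-|A_q(\tau_0)|^2$ of a catalyst equals the sum of the $|A_\nu|^2$ along the path from its child $r$ to the root. The modulus of a converter is constant. Hence
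$$
\sum_{\nu'}c_{\nu\nu'}|A_{\nu'}|^2=\omega_\nu-\mu\delta_\nu,
$$
where $\delta_\nu$ is a real quadratic form in the tree variables $B$, of norm at most $\zeta^2P$.

Let $r$ be a tree node of level $i$, with parents $p,p'$ and catalyst $q$. Let $\tilde r$ be its child, with other parent $r'$ and catalyst $\tilde q$. Then
\begin{align*}
\dot B_r&=g_{i-1}B_pB_{p'}\bar B_q-g_iB_{\tilde r}\bar B_{r'}B_{\tilde q}+i\delta_rB_r,\\
\dot B_q&=g_{i-1}|\zeta f_k/\mathcal E_q|^2B_pB_{p'}\bar B_r+i\delta_qB_q .
\end{align*}
The first term in $\dot B_r$ is absent for leaves, and the second for roots. A converter satisfies $\dot B_\nu=i\delta_\nu B_\nu$.

If we set $\zeta=0$ in this system, the strong variables equal $1$, and each tree variable of level $i$ equals $\chi_2B_i(\chi_2(\tau-\tau_0))$. Along this solution, the linearization of the tree equations has norm at most $4\sum_{i<L}g_i\chi_2B_i$ in $\ell^\infty$. By Proposition~\ref{cascade}, the time integral of this norm is at most $L$, and $e^L\le P$.

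As long as the true solution stays within distance $\zeta$ of this one, the strong variables are $1+O(\zeta^2P)$. If $\zeta P\le1$, Gronwall's lemma then shows that the tree variables also deviate by $O(\zeta^2P)$. Here $P$ is independent of $\zeta$, so this closes the bootstrap for a small $\zeta=1/P$. The same estimates apply to the variational equation, whose data are $O(1/\ell)$. They give $|\partial_XB|\le P$. Finally $B_L(\tau-\tau_0)\ge1/P$ for $|\tau+2|\le\ell$, and we decrease $\zeta$ once more. We may assume $\zeta\le1/N$.
\end{proof}

Fix a real $g\in C_0^\infty(-1,1)$ with $\|g\|_{L^2}=1$. Put $g_b(Y)=g((Y-1)/b)$ and
$$
a(\tau_0,X)=\alpha|\tau_0|^{-1/2}g_b(Y)\,e_5^{\otimes J}.
$$
We take $b\le\ell/10$. The signal then starts to the left of the driver, and has completely crossed it at time $\tau_0+T$.

\begin{prop}\label{signal}
The arguments of the $\beta_j$ and the number $b=1/P$ can be chosen so that the following holds whenever $\alpha^2P\le1$. The solution of \eqref{eqA}--\eqref{eqa} satisfies
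$$
a(-1,-Y)=\alpha\gamma(Y)\,F_1(Y)\otimes\dots\otimes F_J(Y)+\tilde a(Y),
$$
where $|\gamma|=|g_b|$ and, for $|Y-1|\le b$,
$$
\|F_j-f\|\lesssim N^{-1},\qquad|\gamma'|+\|F_j'\|\le P,\qquad\|\tilde a\|+\|\tilde a'\|\le\alpha^3P .
$$
The quantities $P$ do not depend on $\alpha$.
\end{prop}

\begin{proof}
Let $a^0$ solve \eqref{eqa} with $A=A^0$ and without the term $\mathcal R$. On each ray, it is the product of $\alpha|\tau|^{-1/2}g_b$, of a phase, and of $\bigotimes F_j$, where
$$
i\mu\,\partial_\tau F_j=2H(A^{(j)})F_j,\qquad F_j(\tau_0)=e_5 .
$$
This flow is unitary. By Proposition~\ref{driver}, the $Y$-derivatives of $F_j$ and of the phase are therefore at most $P$, independently of $b$.

We solve this equation on the ray $Y=1$, where $X=\tau$. Write $A^{(j)}=A_5e_5+\varrho$, so that $\|\varrho\|\lesssim\zeta$. Then
$$
2H(A^{(j)})F=2\|A^{(j)}\|^2F+\beta^2F_5e_5+2A_5\langle F,\varrho\rangle e_5+2\bar A_5F_5\varrho+O(\zeta^2\|F\|).
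$$
Remove the first two terms by diagonal phase rotations. By Proposition~\ref{driver}, what remains is a two-level system on the span of $e_5$ and $f$. Its coupling coefficient is
$$
2\zeta B_L(\tau-\tau_0)\,\beta_j(\tau)\exp\Big(i\mu\Big[(\omega_{\rm root}-\omega_{\rm conv})(\tau)\,\tau+\int_{\tau_0}^\tau\beta^2\Big]\Big),
$$
and the neglected terms have time integral $O(N^{-2})$, by \eqref{area}. The exponential depends on the converters only through their moduli. We choose the argument of $\beta_j$ to cancel it. By \eqref{area}, the two-level system then maps $e_5$ to a unimodular multiple of $f$. We absorb this constant into $\gamma$. Taking $b$ with $bP\le1/N$ extends the conclusion to $|Y-1|\le b$.

It remains to estimate $A'=A-A^0$ and $a'=a-a^0$. Only the values of $A$ in the strip affect the signal. For fixed $X$, we have $A'=0$ until the strip arrives, and the passage of the strip lasts $O(b)$. The right side of \eqref{eqA} has Lipschitz constant at most $P$ on the relevant ball, independently of $b$. We may assume that $bP\le1$. Since $\|a\|\lesssim\alpha$, Gronwall's lemma gives $|A'|\le\alpha^2P$ in the strip.

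The linear operator in \eqref{eqa} is Hermitian, so Duhamel's formula gives $\|a'\|\le\alpha^3P$. Now let $K=\sup\|\partial_Ya'\|$. We differentiate the two equations, using that $\partial_Y$ at fixed $\tau$ commutes with $\mathcal D$. The same two arguments give
$$
|\partial_XA'|\le P(\alpha^2+\alpha K)\ \text{ in the strip},\qquad K\le P(\alpha^3+\alpha^2K).
$$
Hence $K\le\alpha^3P$.
\end{proof}

For $\tau\ge-1$ we continue $A$ by \eqref{eqA} with $a=0$, which is consistent since the supports are then disjoint. We have $|A|\le P$ and $\|a\|\lesssim\alpha$. Differentiating the equations repeatedly gives
\begin{equation}\label{deriv}
|\partial_{\tau,X}^nA|\le e^{C_nP}\ \text{ on }[\tau_0,0],\qquad\|\partial_{\tau,X}^na\|\le e^{C_nP}\ \text{ on }[\tau_0,-1].
\end{equation}

\section{Concentration of small solutions}\label{sec:conc}

Let $\eta_j=\theta_j^{-1/2}(y_j-\pi/2)$. These are Euclidean coordinates on the box $\mathcal O=\{0<y_j<\pi\}$. A function which is odd in each $y_j$ vanishes on $\partial\mathcal O$, and this symmetry is preserved by \eqref{nls}. Norms involving $\eta$ are taken over $y\in\mathcal O$, with normalized measure. We also use the algebra norm
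$$
\|w\|_{\mathcal A}=\sum_{k\in\Z^{2J}}\int(1+|\xi|+|k|)^2|\hat w(\xi,k)|\,d\xi ,
$$
which is invariant under the linear flow. The next definition makes sense on any rectangular torus of dimension $2J$.

\begin{definition}\label{conc}
A function is \emph{$(N,K)$-concentrated} if it equals $v_*+w_*$, where $v_*,w_*\in H^\infty$ are odd in each $y_j$ and satisfy the following conditions. First, $\|w_*\|_{\mathcal A}\le Ke^{-N}$ and $\|w_*\|_{L^2}\le K$. Second, $m=\|v_*\|_{L^2}^2\le1$ and, for some $R\ge1$,
\begin{gather*}
\|xv_*\|_{L^2}^2\le R^2m,\qquad mN^J\ge RN^3,\qquad\|\nabla v_*\|_{L^2}^2\le KN^2m,\\
\|(\eta+2it_*\nabla_\eta)v_*\|_{L^2}^2+t_*^2\|\nabla_{x,z}v_*\|_{L^2}^2\le KN^{-2}m .
\end{gather*}
\end{definition}

\begin{prop}\label{main}
Let $J$ be larger than an absolute constant, and fix $\Theta$ and $\mu$. There is $K$ such that, for all large $N$, one can find $\theta\in\Theta$, $h\le1/N$ and a smooth solution of \eqref{nls} on $[t_0,t_*]\times\R\times M_{\theta,h}$ with the following properties:
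$$
u(t_0)\in C_0^\infty,\qquad\|u(t_0)\|_{H^s}\le C_sN^{-1/2}\ \text{ for all }s,
$$
and $u(t_*)$ is $(N,K)$-concentrated.
\end{prop}

\begin{proof}
\emph{Step 1: the parameters.} At time $t_0$, the only modes present in \eqref{ansatz} are the leaves, the strong nodes and $e_5^{\otimes J}$. Their frequencies along $M$ are bounded. Their total mass is at most $\kappa P$, and we choose $\kappa=1/P$ so that it is at most $1/N$. Once $\ep$ is exponentially small, derivatives in $x$ cost bounded factors. This gives the bounds on $u(t_0)=U_d(t_0)+U_s(t_0)$.

Let $Z=x+2it\partial_x$ and $m=\|U_s(t_1)\|_{L^2}^2\approx\kappa b\alpha^2$. By Proposition~\ref{signal},
$$
\|ZU_s(t_1)\|_{L^2}\le R_0\sqrt m,\qquad\|\partial_xU_s(t_1)\|_{L^2}\lesssim\sqrt m,
$$
where $1\le R_0\le P$ does not depend on $\alpha$. Put $R=2R_0+1$ and $\alpha^2=N^{4-J}R/(\kappa b)$. Then $RN^3\le mN^J\le P$.

Since $\|e^{it\Delta_M}a\|_{L^\infty}^2\lesssim N^J\alpha^2\le P$, we have
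\begin{equation}\label{Gamma}
\int_{I}\|U_d\|_{L^\infty}^2\,dt+\int_{t_0}^{t_1}\|U_s\|_{L^\infty}^2\,dt\le P,
\end{equation}
independently of $\ep$. We now fix $\ep=e^{-N^A}$, where the absolute constant $A\ge2$ is so large that the quantities $P$ in \eqref{deriv} and \eqref{Gamma} are $O(N^{A-1})$. All derivatives of the envelopes are then $\lp1$. From now on $\log(1/\ep)$ counts as a $P$.

\emph{Step 2: the torus.} Put $\mathcal M(t)=\|e^{it\partial_y^2}f\|_{L^\infty}^2$. On an interval $I'$ of length at most $1$ we have
$$
\int_{I'}\|e^{it\partial_y^2}f\|_{L^4}^4\,dt\lesssim|I'|^{1/2}.
$$
To see this, majorize $1_{I'}$ by a function with Fourier support in $[-1/|I'|,1/|I'|]$ and use Schur's test. For fixed $k_1+k_2$, the number $k_1^2+k_2^2$ lies in a given interval of length $2/|I'|$ for only $O(|I'|^{-1/2})$ values of $k_1$.

Bernstein's inequality gives $\mathcal M(t)\lesssim N^{1/2}\|e^{it\partial_y^2}f\|_{L^4}^2$. So for $|t|\ge N^{-3/2}$, the mean of $\mathcal M(\theta_jt)$ in $\theta_j$ is
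$$
\lesssim N^{1/2}\min(1,|t|)^{-1/4}\le N^{7/8}.
$$
By Fubini's theorem and Chebyshev's inequality, we can choose $\theta\in\Theta$ satisfying \eqref{dioph} and
\begin{equation}\label{norefocus}
\int_{t_1}^{t_*}\prod_j\big(1+\mathcal M(\theta_jt)\big)\frac{dt}{\jt}\le N^{7J/8}P .
\end{equation}
We then choose the $\lambda$'s by Proposition~\ref{res}.

\emph{Step 3: the signal after $t_1$.} Let $V$ and $V_0$ be the solutions of \eqref{nls} and of the linear equation which equal $U_s(t_1)$ at $t_1$. They do not depend on $z$. We use the one-dimensional inequality
\begin{equation}\label{decay}
\|F\|_{L^\infty_x}^2\lesssim\jt^{-1}\|F\|_{L^2_x}\big(\|ZF\|_{L^2_x}+\|\partial_xF\|_{L^2_x}\big).
\end{equation}
Apply it to $V_0$ for fixed $y$. The three norms on the right are invariant under the linear flow in $x$, so they can be read from Proposition~\ref{signal}. An element of $\HH$ has supremum $\lesssim N^{1/2}$ times its norm. Hence the squared supremum of $e^{i\theta_jt\partial_y^2}F_j$ is $\lesssim1+\mathcal M(\theta_jt)$, and that of $e^{i\theta_jt\partial_y^2}F_j'$ is at most $P$. The term $\tilde a$ contributes $\alpha^6N^JP\le\alpha^2$. Thus
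$$
\|V_0(t)\|_{L^\infty}^2\le\alpha^2P\jt^{-1}\prod_j\big(1+\mathcal M(\theta_jt)\big).
$$
By \eqref{norefocus}, $\int_{t_1}^{t_*}\|V_0\|_{L^\infty}^2\le N^{-J/8}P$.

Let $\rho(t)=\int_{t_1}^t\|V\|_{L^\infty}^2$, and suppose that $\rho\le N^{-J/10}$. Put
$$
\|F\|_*=\|(1-N^{-2}\Delta_y)^JF\|_{L^2}.
$$
The analogue of \eqref{moser} holds in this norm, uniformly in $N$. Moreover $Z(|V|^2V)=2|V|^2ZV-V^2\overline{ZV}$. Duhamel's formula and Gronwall's lemma give
\begin{equation}\label{VV0}
\|V-V_0\|_*+\|\partial_x(V-V_0)\|_{L^2}+R_0^{-1}\|Z(V-V_0)\|_{L^2}\lesssim\rho\sqrt m .
\end{equation}
Now use the Sobolev embedding in $y$ at scale $1/N$, and the proof of \eqref{decay} with all the $y$-derivatives placed on the first factor. We get
$$
\|V-V_0\|_{L^\infty}^2\lesssim N^J\jt^{-1}\rho^2R_0m\le\rho^2P\jt^{-1}.
$$
Hence $\rho\le N^{-J/8}P+\rho^2P$. For large $J$ this improves the assumption. So $V$ exists up to $t_*$ and $\rho(t_*)\le N^{-J/10}$. Also $\|V(t)\|_{L^\infty}^2\le P/\jt$ and $\|V(t)\|_{H^s}\lp1$.

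We check that $v_*=V(t_*)$ satisfies Definition~\ref{conc}. The bounds on $xv_*=Zv_*-2it_*\partial_xv_*$ and on $\nabla v_*$ follow from \eqref{VV0}. By Proposition~\ref{signal} and \eqref{VV0}, $v_*$ is the product of a function of $x$ and of $\bigotimes_je^{i\theta_jt_*\partial_y^2}f$, up to an error which is $O(\sqrt m/N)$ in the norm $\|\cdot\|_*$. The last condition therefore follows from \eqref{loc}.

\emph{Step 4: the full solution.} Let $U=U_d+U_s$ on $[t_0,t_1]$ and $U=U_d+V$ on $[t_1,t_*]$. We claim that $(i\partial_t+\Delta)U-\mu|U|^2U$ is negligible.

The linear terms omitted from \eqref{eqA}--\eqref{eqa} are $2i(h\lambda_\nu/\kappa)\partial_XA_\nu$ and $\ep\kappa^{-2}\partial_X^2$ applied to the envelopes. They carry the factor $\ep^{3/2}$, so they are $\lp h$ in $L^1_tH^s$.

The cubic terms of \eqref{ansatz} which were omitted number at most a power of $N$. Each has the form considered in Proposition~\ref{osc}.
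\begin{itemize}
\item Those with $\sigma=0$ fall under case (i), by Proposition~\ref{res} and \eqref{dioph}.
\item Those with $\sigma=-1$ or $2$ fall under case (ii).
\item If $\sigma=1$, then $E'-E=2\sum\theta_jm_j+O(h^2P)$. Either some $m_j$ is nonzero, or the term contains two distinct classes, and then $|\xi_0|\ge h/P$. So case (iii) applies.
\end{itemize}

It remains to treat the products of $U_d$ and $V$ on $[t_1,t_*]$. There $U_d$ is supported in $Y\ge3/2$, while $V(t_1)$ is supported in $Y\le5/4$. Let $\chi\ge0$ be smooth, equal to $0$ for $Y\le5/4$ and to $1$ for $Y\ge3/2$. Since $Y=x/\kappa t$,
$$
\frac d{dt}\int\chi(Y)|V|^2=-\frac1{\kappa t^2}\int\chi'(Y)\Re(\bar V\,ZV).
$$
So the mass of $V(t)$ on the support of $U_d(t)$ is at most $P/\jt$. The $L^1_tL^2$ norm of the products is then at most
$$
P\int_{t_1}^{t_*}\big(\ep+\ep^{1/2}\jt^{-1/2}\big)\jt^{-1/2}\,dt\lp\ep^{1/2}.
$$
By \eqref{moser} they satisfy \eqref{crit}. This proves the claim.

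By \eqref{Gamma} and Step 3, Proposition~\ref{stab} applies. Put $w_*=U_d(t_*)+(u-U)(t_*)$. Then $\|w_*\|_{\mathcal A}\lp\ep^{1/3}$ and $\|w_*\|_{L^2}\lesssim1$. All these functions are odd in each $y_j$. Hence $u(t_*)=v_*+w_*$ is concentrated.
\end{proof}

\section{Proof of Theorem \ref{blowup}}

\begin{prop}\label{virial}
Fix $J\ge3$, a number $K$, and a compact family of rectangular tori of dimension $2J$. Let $N$ be large and $\mu=-1$. If $u(t_*)$ is $(N,K)$-concentrated, then $u$ does not extend smoothly to $[t_*,2N^{-2}]$.
\end{prop}

\begin{proof}
Suppose that it does. Let $w$ be the solution of \eqref{nls} with $w(t_*)=w_*$. By the local theory in $\mathcal A$, it is smooth on $[t_*,1]$ and $|w|+|\nabla w|+|\partial_tw|\lesssim e^{-N}$. Put $v=u-w$, so that $\|v\|_{L^2}\lesssim1$. Then $i\partial_tv+\Delta v=-\nabla_vG$, where
$$
G(v,w)=\tfrac14\big(|v+w|^4-|w|^4\big)-\Re(|w|^2w\bar v)\ge0 .
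$$
We have $G=\frac14|v|^4+O(|w||v|^3+|w|^2|v|^2)$, with the corresponding bound for $\nabla_vG$, and $|\nabla_wG|\lesssim|v|^3+|w||v|^2$. Also $\int(|v|^3+|v|^2)\lesssim1+\|v\|_{L^4}^2$.

Let $\mathcal V=\int|\eta|^2|v|^2$ and $Q=\Im\int\bar v\,\eta\cdot\nabla_\eta v$. Up to errors $O(e^{-N}(1+\|v\|_{L^4}^2))$, the time derivatives of $\|v\|_{L^2}^2$ and of $\frac12\|\nabla v\|_{L^2}^2-\int G$ vanish, and
$$
\mathcal V'=4Q,\qquad Q'=2\|\nabla_\eta v\|_{L^2}^2-\frac J2\|v\|_{L^4}^4-\int_{\partial\mathcal O}(\eta\cdot\mathbf n)|\partial_{\mathbf n}v|^2 .
$$
In the last identity we wrote $\Re(\overline{\nabla_vG}\,\eta\cdot\nabla_\eta v)$ as $\eta\cdot\nabla_\eta G$ minus a term containing $\nabla w$, and used that $G=0$ on $\partial\mathcal O$. The boundary integral is nonnegative.

Put $S(t)=\int_{t_*}^t\|v\|_{L^4}^4$ and $\mathfrak e(t)=e^{-N}(1+S(t)^{1/2})$. Integrating these relations, we obtain $\|v\|_{L^2}^2=m+O(\mathfrak e)$,
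\begin{equation}\label{kin}
\|\nabla v\|_{L^2}^2\le\|\nabla v_*\|_{L^2}^2+\tfrac12\|v\|_{L^4}^4+C\big(\mathfrak e+e^{-N}\|v\|_{L^4}^2\big),
\end{equation}
and
\begin{equation}\label{vir}
\mathcal V(t)\le p(t)-(2J-4)\int_{t_*}^tS+C\mathfrak e(t).
\end{equation}
Here, by Definition~\ref{conc},
$$
p(t)=\|(\eta-2i(t-t_*)\nabla_\eta)v_*\|_{L^2}^2+4(t-t_*)^2\|\nabla_{x,z}v_*\|_{L^2}^2\lesssim m(N^{-2}+N^2t^2).
$$
Recall that $m\ge N^{-J}$, which is much larger than $e^{-N}$.

We claim that $S(0)>N^{1/2}m$. If not, \eqref{kin} gives $\int_{t_*}^0\|\nabla v\|_{L^2}^2\lesssim N^{1/2}m$. Let $\chi$ be a cutoff equal to $1$ on $[-2,2]$ and supported in $[-3,3]$. On $[t_*,0]$, the quantity $\int\chi(x/R)|v|^2$ changes by at most
$$
C\sqrt m\int_{t_*}^0\|\partial_xv\|_{L^2}\,dt+C\mathfrak e(0)\lesssim N^{-1/2}m .
$$
It is at least $3m/4$ initially. For $t\in[-N^{-2},0]$, \eqref{vir} gives $\mathcal V\lesssim mN^{-2}$. At these times, a mass at least $m/2$ therefore lies in
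\begin{equation}\label{set}
\{|x|\le3R,\ |\eta|\le C/N\},
\end{equation}
a set of measure $O(RN^{-J})$. Hence $\|v\|_{L^4}^4\gtrsim m^2N^J/R\ge N^3m$. So $S(0)\gtrsim Nm$, a contradiction.

Now let $F(t)=\int_{t_*}^tS$. For $t\in[N^{-2},2N^{-2}]$, the claim gives $F\ge N^{-3/2}m$. This is much larger than both $p(t)$ and $e^{-N}$. Since $\mathcal V\ge0$, \eqref{vir} yields $F\lesssim e^{-N}(F')^{1/2}$, that is, $-(1/F)'\gtrsim e^{2N}$. Integrating over the interval gives $N^{3/2}/m\gtrsim N^{-2}e^{2N}$. This is false for large $N$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{blowup}]
Fix $J$ as in Proposition~\ref{main} and put $d_0=2J$. Solutions lift to products, so it is enough to treat $d=2J$. Let $\mathcal G_n$ be the interior of the set of $\mathbf L$ for which some $u_0\in C_0^\infty$ with $\|u_0\|_{H^n}<1/n$ leads to blow-up in finite time. By Baire's theorem, it suffices to show that $\mathcal G_n$ is dense.

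Every nonempty open subset of $(0,\infty)^{2J}$ contains a point whose coordinates come in pairs $(a_j\Lambda_j,b_j\Lambda_j)$, with $a_j,b_j$ positive integers. Choose a small box $\Theta$ around the point $\theta_j=(2\pi/\Lambda_j)^2$. For $\theta\in\Theta$ and small $h$, the torus $M_{\theta,h}$ has a cover, of degrees $a_j$ and $b_j$, whose side lengths lie in the given open set. Solutions lift to this cover with the same normalized Sobolev norms.

Apply Proposition~\ref{main} with $N$ large. Keep $u(t_0)$ fixed, and perturb the $2J$ coefficients of $\Delta_M$ slightly. The solution on $[t_0,t_*]$ depends continuously on these coefficients, in every $H^s$. Adding the change in $u(t_*)$ to $w_*$, we see that $u(t_*)$ remains $(N,2K)$-concentrated. By Proposition~\ref{virial}, the solution blows up for all these tori. After a translation in time, we have found an open subset of $\mathcal G_n$ inside the given open set.
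\end{proof}

\section{Proof of Theorem \ref{generic}}

\begin{prop}\label{large}
Under the assumptions of Proposition~\ref{virial}, but for either sign $\mu$, one has $\|u(t)\|_{L^\infty}>N^{1/4}$ at some time $t\ge t_*$ in the lifespan of $u$.
\end{prop}

\begin{proof}
Otherwise $u$ exists on $[t_*,0]$. Define $v$ and $w$ as before. Since $||u|^2u-|w|^2w|\lesssim N^{1/2}|v|$, we have
$$
\|v(0)-e^{-it_*\Delta}v_*\|_{L^2}\lesssim N^{1/2}|t_*|\sqrt m=o(\sqrt m).
$$
The inequality $\mathcal V\le p$ and the estimate of the flux in $x$ hold for the linear flow. So $e^{-it_*\Delta}v_*$ has mass at least $m/2$ in the set \eqref{set}. Hence $\|v(0)\|_{L^\infty}^2\gtrsim mN^J/R\ge N^3$, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{generic}]
Repeat the Baire argument of the previous section for each sign, using Proposition~\ref{large} in place of Proposition~\ref{virial}. Intersect the resulting sets with $\mathcal G$. For $\mathbf L$ in the intersection, we obtain solutions $u_n$ and times $T_n$ with
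$$
\|u_n(0)\|_{H^n}<1/n,\qquad\|u_n(T_n)\|_{L^\infty}>n .
$$

For an integer $K$, let $O_K\subset H^s$ be the set of data whose solution satisfies $\|u(t)\|_{L^\infty}>K$ for some $t<T_+$. It is open by continuous dependence. We show that it is dense.

Let $u_0\notin O_K$. Its solution $u$ is bounded by $K$, hence global. Fix $n>\max(s,2K+1)$, and let $u_n^c$ be the translate of $u_n$ by $c$ in the variable $x$. The orbits of $u$ and $u_n$ on $[0,T_n]$ are compact in the algebra $H^s$, in which compactly supported functions are dense. So $u+u_n^c$ solves \eqref{nls} up to an error which tends to zero in $L^1([0,T_n];H^s)$ as $c\to\infty$.

By Gronwall's lemma, for large $c$ the solution with data $u_0+u_n^c(0)$ exists on $[0,T_n]$ and is within distance $1$ of $u+u_n^c$ in $L^\infty$. These data belong to $O_K$, and lie within distance $1/n$ of $u_0$. Thus $O_K$ is dense. The set in the statement is $\bigcap_KO_K$.
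\end{proof}

\end{document}
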